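# The number of components of the moduli space of surfaces of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of surfaces of general type with $K^2\le y$ has $y^{\Theta(y)}$ irreducible components and $y^{\Theta(y)}$ connected components. The same law holds for canonically polarized manifolds of any dimension $n\ge2$. The upper bound follows from a general estimate for Hilbert schemes of normal varieties. We also construct exponentially many pairwise homeomorphic, simply connected, infinitesimally rigid surfaces with ample canonical class.

## 1. Introduction

We work over $\mathbb C$. Let $\iota(y)$ and $\gamma(y)$ be the numbers of irreducible and connected components of Gieseker's moduli space [Gi] of surfaces of general type with $K^2\le y$. Only $O(y^2)$ pairs $(K^2,\chi)$ occur, so the growth rates below are the same whether one sums or maximizes over these pairs.

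The best previous bounds that I know of are the following.

* Catanese [Ca] proved that, for $K^2=y$ and fixed $\chi$, at most $y^{77y^2}$ irreducible components contain regular surfaces.
* Manetti [Ma] found sequences of simply connected surfaces with $K^2=y$ whose homeomorphism type contains at least $y^{(\log y)/5}$ deformation types.
* Lönne and Penegini found $y^{c(\log y)^2}$ components of regular surfaces [LP1], and later $\exp(y^{1/2+o(1)})$ such components [LP2]. Their surfaces have infinite fundamental group.

We determine the order of growth, with no regularity assumption and in every dimension.

**Theorem A.** *There are constants $0<c<C$ such that, for all large $y$,*
$$y^{cy}\le \gamma(y)\le\iota(y)\le y^{Cy}.$$
*Similarly, fix $n\ge2$ and consider projective $n$-dimensional manifolds with $K$ ample and $K^n\le v$. For large $v$, each of the following numbers lies between $v^{c_nv}$ and $v^{C_nv}$, where $0<c_n<C_n$: the number of irreducible components of their moduli space, of deformation types, of diffeomorphism types, and of fundamental groups.*

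The new part is the upper bound. The matching lower bound adapts the argument of Burger, Gelander, Lubotzky and Mozes [BGLM] for hyperbolic manifolds. We deduce the upper bound from the following estimate, which is independent of the ambient space.

**Theorem B.** *For every $n\ge1$ there is a constant $C_n$ with the following property. For all $N$, $d\ge2$ and $g\ge0$, at most*
$$d^{\,C_n\,d\,(1+g/d)^n}$$
*irreducible components of $\operatorname{Hilb}(\mathbb P^N)$ contain a normal variety of dimension $n$, degree $d$ and sectional genus $g$.*

The lower bound in Theorem A comes from fundamental groups. Our last theorem shows that exponential growth persists without them.

**Theorem C.** *There is $c>0$ such that, for every $k\ge2$, there are at least $c\,2^k$ pairwise non-isomorphic smooth projective surfaces $S$ with*
$$K_S\text{ ample},\qquad \pi_1(S)=1,\qquad H^1(S,T_S)=0,$$
$$K_S^2=1158560k+288990,\qquad \chi(\mathcal O_S)=153700k+38405 .$$
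*Each is an isolated point of the moduli space. For fixed $k$ they are all orientedly homeomorphic.*

Consider the number of components with $K^2\le y$ of regular surfaces, or of simply connected surfaces, or the largest such number within one simply connected homeomorphism type. By Theorems A and C, each lies between $e^{cy}$ and $e^{Cy\log y}$, and so equals $\exp(y^{1+o(1)})$. For these restricted counts I do not know whether the factor $\log y$ is needed.

Bauer and Catanese asked for an infinitesimally rigid surface of general type that is not a $K(\pi,1)$ [BC, Question 1.5 A]. Theorem C gives simply connected examples.

**Methods.** For Theorem B we project to a hypersurface and rebuild it, order by order, from a nodal plane section. The plane sections lie in a Severi variety of small dimension and degree, and the reconstruction needs few further parameters. The principle that extensions of a curve are governed by negative twists of its normal bundle is classical; see [Za]. For Theorem C we use abelian covers branched on rigid configurations, in the tradition of [Hi], [Pa] and [BC], together with base changes indexed by coloured paths.

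## 2. Proof of Theorem B

Put
$$\nu=d(1+g/d)^n\ge d+g,\qquad \delta=\tbinom{d-1}{2}-g .$$
We may assume $\delta\ge0$ and $N\geq n+1$. In this section all implied constants depend only on $n$.

### 2.1. Two degree bounds

The degree of a closed subset of affine space is the sum of the degrees of its irreducible components. We use the following form of Bézout's theorem (cf. [HS]).

**Lemma 2.1.** *Let $V$ be a closed subset of an affine space with $\dim V\le k$. A subset of $V$ cut out by any number of polynomials of degree at most $D$, where $D\geq1$, has at most $D^k\deg V$ irreducible components.*

*Proof.* We may assume $V$ irreducible. Either all the polynomials vanish on $V$, or one of them cuts out a subset of smaller dimension and of degree at most $D\deg V$. Use induction on $k$. ∎

Let $\mathcal P_e$ be the space of polynomials of degree at most $e$ in $u=(u_1,u_2)$, identified with ternary forms of degree $e$. Let $V^\circ\subset\mathcal P_d$ be the set of equations of integral projective curves of degree $d$ whose singularities are exactly $\delta$ nodes, none at infinity. This set is locally closed. Its closure $V$ is the cone over the Severi variety. It has dimension $3d+g$, and its degree is the number $N_{d,g}$ of irreducible curves of degree $d$ and genus $g$ through $3d+g-1$ general points.

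**Lemma 2.2.** $N_{d,g}\le d^{O(d+g)}$.

*Proof.* We use the floor diagram formula of Brugallé and Mikhalkin [BM], as stated in [FM, Theorem 1.6]. A labelled floor diagram is a connected graph on $\{1,\dots,d\}$ with $d+g-1$ edges, directed upwards and carrying positive integer weights. At each vertex the outgoing weight exceeds the incoming weight by at most $1$. The number $N_{d,g}$ is the sum, over all diagrams, of the product of the squared weights times the number of markings. Markings are equivalence classes of certain linear orders on a set of $3d+g-1$ elements.

The total weight leaving $\{1,\dots,j\}$ is at most $j$, so all weights are at most $d$. Hence there are at most $d^{3(d+g-1)}$ diagrams, and
$$N_{d,g}\le d^{5(d+g-1)}(3d+g-1)!\,.$$
Finally, $3d+g-1\le d^3$. ∎

### 2.2. Admissible hypersurfaces

Let $t=(t_1,\dots,t_{n-1})$. Consider polynomials of total degree at most $d$,
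$$F(u,t)=\sum_\alpha f_\alpha(u)t^\alpha,\qquad f_\alpha\in\mathcal P_{d-|\alpha|},\qquad f:=f_0\in V^\circ ,$$
with $f_\alpha=0$ for $|\alpha|>d$. Let $h$ be the determinant of the $2\times2$ Hessian matrix of $f$. It does not vanish at a node $P$ of $f$. So for small $t$ the function $F(\cdot,t)$ has a unique critical point $u_P(t)$ near $P$. Write its critical value as
$$c_P(t)=F(u_P(t),t)=\sum_{\alpha\ne0}c_{P,\alpha}t^\alpha .$$
We call $F$ **admissible** if $c_P\equiv0$ for every node $P$.

**Lemma 2.3.** *Let $X\subset\mathbb P^N$ be a normal variety with invariants $n,d,g$. In general coordinates, projection to the first $n+2$ coordinates maps $X$ finitely and birationally onto a hypersurface with an admissible affine equation.*

*Proof.* A general projection is finite and birational onto a hypersurface $\{F=0\}$ of degree $d$. Since $X$ is normal, a general curve section of $X$ is smooth and connected of genus $g$. The plane curve $F(u,0)=0$ is a general projection of such a section, so $f\in V^\circ$.

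This holds for an open set of coordinate systems. Therefore the curve $F(u,t)=0$ has $\delta$ nodes for every small $t$. Its singular points lie near those of $f$, so they must be the $\delta$ points $u_P(t)$. ∎

Give every partial derivative of $f_\beta$, including $f_\beta$ itself, the *weight* $|\beta|$.

**Lemma 2.4.** *For each $\alpha$ with $k=|\alpha|\ge1$ there is a universal polynomial $\Pi_\alpha$ in the partial derivatives of the $f_\beta$ with $|\beta|<k$, such that:*

1. *every monomial of $\Pi_\alpha$ has $4k+1$ factors and total weight $k$;*
2. *$F$ is admissible if and only if $h^{2|\alpha|}f_\alpha+\Pi_\alpha$ vanishes at the nodes of $f$ for all $1\le|\alpha|\le d^3$.*

*Proof.* Write $u_P(t)=P+\sum_{\alpha\neq0}U_\alpha t^\alpha$ and take the coefficient of $t^\alpha$ in $\nabla_uF(u_P(t),t)=0$. This expresses $\operatorname{Hess}f(P)\,U_\alpha$ as a universal linear combination of products. Each product consists of one derivative of some $f_\beta$ at $P$ and one coordinate of each of $U_{\alpha_1},\dots,U_{\alpha_\ell}$. Here $\beta+\sum\alpha_i=\alpha$, and either $\beta\ne0$ or $\ell\ge2$. In particular $\sum(2|\alpha_i|-1)\le2k-2$. By induction and Cramer's rule, $h(P)^{2k-1}U_\alpha$ is a universal polynomial of degree $4k-2$ and weight $k$ in the derivatives at $P$.

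Now expand $F(u_P(t),t)$. Since $\nabla f(P)=0$, the difference $c_{P,\alpha}-f_\alpha(P)$ is a combination of products of the same kind in which $|\beta|$ and all $|\alpha_i|$ are less than $k$. Thus
$$h(P)^{2k}c_{P,\alpha}=(h^{2k}f_\alpha+\Pi_\alpha)(P),$$
with $\Pi_\alpha$ as in (1).

It remains to show that $c_P\equiv0$ if $c_P$ vanishes to order greater than $d^3$. Restrict $t$ to a line through $0$. The germ $(u_P(t),t)$ lies on an irreducible curve in $\mathbb A^3$ that is a component of $\{\nabla_uF=0\}$, and so has degree at most $d^2$. By Bézout's theorem, $F$ vanishes on this germ either identically or to order at most $d^3$. ∎

Next we describe the coordinates lost under projection. Homogenize an admissible $F$ to a form in $x_0,\dots,x_{n+1}$. The hypersurface $Y_F=\{F=0\}$ is integral, because its section by the plane $t=0$ is. Let $X_F$ be its normalization. Consider the linear equations
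$$G_i\,\partial_jF-G_j\,\partial_iF=A_{ij}F\qquad(0\le i<j\le n+1)$$
in forms $G_i$ of degree $d$ and $A_{ij}$ of degree $d-1$. Their matrix $M(F)$ has size $d^{O(1)}$, and its entries are linear in the coefficients of $F$. A solution defines a rational section $\phi=G_i/\partial_iF$ of $\mathcal O_{Y_F}(1)$, for any $i$ with $\partial_iF\ne0$.

**Lemma 2.5.** *The sections $\phi$ obtained in this way are exactly the elements of $H^0(X_F,\mathcal O(1))$.*

*Proof.* At a point of the plane $t=0$, the hypersurface $Y_F$ is either smooth or, by the Morse lemma with parameters, analytically of the form $\{xy=0\}$. In the second case the partial derivatives generate the ideal $(x,y)$. A meromorphic function $\phi$ on $\{xy=0\}$ is regular on both branches if and only if $x\phi$ and $y\phi$ are regular on $\{xy=0\}$. So, near the plane section, $\phi$ is regular on $X_F$ if and only if all $\phi\,\partial_iF$ are regular on $Y_F$.

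Every divisor of $Y_F$ meets the plane. Both $X_F$ and $Y_F$ satisfy Serre's condition $S_2$. Hence regularity near the plane section is equivalent to regularity everywhere. Finally, every section of $\mathcal O_{Y_F}(d)$ comes from a form of degree $d$. ∎

### 2.3. The main estimate

**Proposition 2.6.** *Let $\Phi$ be any finite set of admissible polynomials. There are at most $d^{O(\nu)}$ algebraic families $(F_\tau)_{\tau\in T}$ of admissible polynomials, each with $T$ irreducible and $\operatorname{rank}M(F_\tau)$ constant, which together contain $\Phi$. The implied constant does not depend on $\Phi$.*

*Proof.* Let $\Phi_0\subset V^\circ$ be the set of polynomials $F(u,0)$ with $F\in\Phi$. As this set is finite, the general linear maps chosen below can be made to work for all its members at once.

*Step 1: equations for vanishing at the nodes.* Put $e=5d^4$. The polynomials in Lemma 2.4(2) lie in $\mathcal P_e$. Let
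$$J(f):\mathcal P_{e-d+1}^{\oplus3}\to\mathcal P_e$$
be multiplication by the three partial derivatives of the ternary form $f\in V^\circ$. These derivatives generate the ideal sheaf of the reduced set of nodes. Their Koszul complex is exact outside this finite set, and
$$H^1(\mathbb P^2,\mathcal O(e-2d+2))=H^2(\mathbb P^2,\mathcal O(e-3d+3))=0.$$
Hence the image of $J(f)$ is the space of all elements of $\mathcal P_e$ that vanish at the nodes. It has codimension $\delta$, since $e\ge\delta$.

Choose a general subspace $W$ of the source, of dimension $\dim\mathcal P_e-\delta$, and a general subspace $\mathbb C^\delta\subset\mathcal P_e$. The map
$$W\oplus\mathbb C^\delta\to\mathcal P_e,\qquad (a,b)\mapsto J(f)a+b,$$
is invertible for $f\in\Phi_0$. Let $\Theta_0(f)$ be its determinant, and let $E(f):\mathcal P_e\to\mathbb C^\delta$ be the second component of its adjugate. Both have degree $d^{O(1)}$ in the coefficients of $f$. For $f\in V^\circ$ with $\Theta_0(f)\ne0$ we have $\ker E(f)=\operatorname{im}J(f)$. For such $f$, admissibility is therefore equivalent to
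$$E(f)\big(h^{2|\alpha|}f_\alpha+\Pi_\alpha\big)=0\qquad(1\le|\alpha|\le d^3).\tag{1}$$

*Step 2: counting free parameters.* Let $1\le k\le d$. Forms of degree $d-k$ through the nodes restrict injectively to sections of $\omega_C(3-k)$, where $C$ is the normalization of $\{f=0\}$. So they form a space of dimension at most
$$b_k=\max\{0,\;2g-1+(3-k)d\}.$$
We have $b_k\le2(d+g)$, and $b_k=0$ for $k\ge3+2g/d$. Hence
$$b:=\sum_{1\le|\alpha|\le d}b_{|\alpha|}\le2(d+g)(4+2g/d)^{n-1}=O(\nu).\tag{2}$$

*Step 3: reconstruction.* Choose general linear maps $\lambda_k:\mathcal P_{d-k}\to\mathbb C^{b_k}$. By Step 2, for $f\in\Phi_0$ the map
$$\mathcal P_{d-k}\to\mathbb C^\delta\oplus\mathbb C^{b_k},\qquad R\mapsto\big(E(f)(h^{2k}R),\,\lambda_kR\big)$$
is injective. Compose it with a general linear map $\mu_k$ back to $\mathcal P_{d-k}$. The result is an endomorphism $B_k(f)$ that is invertible for $f\in\Phi_0$. Put $\Theta=\Theta_0\prod_{k=1}^d\det B_k$.

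Given $f\in V^\circ$ with $\Theta(f)\ne0$ and $z=(z_\alpha)\in\bigoplus_\alpha\mathbb C^{b_{|\alpha|}}=\mathbb C^b$, define recursively
$$f_\alpha=B_k(f)^{-1}\mu_k\big(-E(f)\Pi_\alpha,\;z_\alpha\big)\qquad(1\le k=|\alpha|\le d).\tag{3}$$
Set $\Psi(f,z)=\sum f_\alpha t^\alpha$. By (1), every $F\in\Phi$ is a value of $\Psi$: take $z_\alpha=\lambda_{|\alpha|}f_\alpha$.

*Step 4: the degree of $\Psi$.* Write (3) as $\Theta f_\alpha=\Lambda_k(f)(\Pi_\alpha,z_\alpha)$, where $\Lambda_k(f)$ is a linear map with polynomial entries of degree $d^{O(1)}$. Choose $D_0=d^{O(1)}$ with $D_0\geq\deg\Theta$ and $D_0\geq\deg\Lambda_k+4d+1$ for all $k$. We claim that $\Theta^{2k-1}f_\alpha$ is polynomial in $(f,z)$ of degree at most $(2k-1)D_0$.

A monomial of $\Pi_\alpha$ has weight $k$, and all its factors have weight less than $k$. So it has $\ell\ge2$ factors of positive weight. By induction, its product with $\Theta^{2k-2}=\Theta^{2k-\ell}\Theta^{\ell-2}$ is polynomial of degree at most
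$$(2k-\ell)D_0+(\ell-2)D_0+4k+1=(2k-2)D_0+4k+1.$$
The same bound holds for $\Theta^{2k-2}z_\alpha$. Applying $\Lambda_k(f)$ proves the claim.

*Step 5: counting components.* For an integer $\rho$, consider the set of $(f,z)\in V^\circ\times\mathbb C^b$ such that $\Theta(f)\neq0$, $\Psi(f,z)$ is admissible, and $M(\Psi(f,z))$ has rank $\rho$. Substitute $\Psi$ into the equations (1) and into the minors of $M$ of size $\rho+1$, and clear denominators. By Step 4, our set is open in a subset of $V\times\mathbb C^b$ cut out by polynomials of degree $d^{O(1)}$. By Lemmas 2.1 and 2.2 and by (2), it has at most
$$N_{d,g}\cdot d^{O(3d+g+b)}=d^{O(\nu)}$$
irreducible components. There are $d^{O(1)}$ values of $\rho$. Take all these components as the varieties $T$. ∎

### 2.4. End of the proof

Let $T$ be one of these families. The kernels of $M(F_\tau)$ form a vector bundle on $T$. Let $\widetilde T$ be the total space of the direct sum of $N-n-1$ copies of this bundle. It is irreducible. By Lemma 2.5, a point $\tau\in\widetilde T$ gives a morphism
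$$(x_0:\dots:x_{n+1}:\phi_1:\dots:\phi_{N-n-1}):X_{F_\tau}\to\mathbb P^N ,$$
birational onto a variety $X_\tau$ of degree $d$.

*Claim. The normal varieties among the $X_\tau$ lie on a single irreducible component of the Hilbert scheme.*

The smooth loci of the hypersurfaces $Y_{F_\tau}$ form a smooth family $\mathcal U\to\widetilde T$ with irreducible fibres. The formulas $\phi=G_i/\partial_iF$ define a morphism $\mathcal U\to\widetilde T\times\mathbb P^N$. Over a dense open set $T'\subset\widetilde T$, the closure of its image is flat with fibres $X_\tau$. Let $\mathcal H$ be the closure of the image of $T'$ in the Hilbert scheme. It is irreducible.

Suppose $X_{\tau_0}$ is normal. Choose a smooth connected curve $C\to\widetilde T$ that passes through $\tau_0$ and meets $T'$. The closure of the image of $\mathcal U_C$ in $C\times\mathbb P^N$ is integral and flat over $C$. Its fibre at a point over $\tau_0$ has pure dimension $n$ and degree $d$, and contains $X_{\tau_0}$. So this fibre is generically reduced with support $X_{\tau_0}$. By Hironaka's lemma [Ha, III.9.12], a generically reduced Cartier divisor with normal support on a variety is reduced. Hence the fibre equals $X_{\tau_0}$, and $[X_{\tau_0}]\in\mathcal H$. This proves the claim.

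Now take any finite number of components as in Theorem B. Being a normal variety is an open condition, so on each component we can choose a normal variety that lies on no other component. Components are invariant under $\mathrm{PGL}_{N+1}$, so we may assume that these varieties are in general coordinates. Apply Proposition 2.6 to the equations given by Lemma 2.3. By Lemma 2.5, each chosen variety is some $X_\tau$. By the claim, no two come from the same $\widetilde T$. So there are at most $d^{O(\nu)}$ of them. ∎

## 3. Proof of Theorem A

**Upper bound.** A canonical model of a surface with $K^2=y$ is normal, and $|5K|$ embeds it [Bo]. The image has degree $d=25y$ and sectional genus $g=15y+1\le d$, and it can be placed in $\mathbb P^{d+1}$. In the part of the Hilbert scheme with these invariants $d,g$, consider the integral surfaces with at most Du Val singularities, ample canonical class and $K^2=y$. They form an open subset, which maps onto the moduli space for $K^2=y$. Since $d(1+g/d)^2\le100y$, Theorem B shows that this moduli space has at most $(25y)^{O(y)}$ irreducible components. Summing over the values of $K^2$ gives $\iota(y)\le y^{O(y)}$.

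In dimension $n$ there is $m=m(n)\geq 2$ such that $mK$ is very ample on every canonically polarized manifold [De]. Then $d=m^nK^n$ and $2g-2=(n-1+1/m)d$, so $d(1+g/d)^n=O_n(K^n)$. The same argument bounds the number of irreducible components of the moduli space [Vi]. This number bounds the other three in the theorem, by Ehresmann's theorem.

**Lower bound.** It suffices to produce enough fundamental groups. Fix a compact ball quotient surface $B$ that fibres over a curve of genus at least $2$. An example is Hirzebruch's exponent $5$ cover associated with the complete quadrangle [Hi]. Then $\pi_1(B)$ surjects onto the free group of rank $2$.

This free group has at least $k!$ subgroups of index $k$. Indeed, send one generator to the cycle $(1\,2\,\cdots\,k)$ and the other to any permutation, and take the stabilizer of $1$. So $\pi_1(B)$ has at least $(k-1)!$ conjugacy classes of subgroups of index $k$.

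Fix a connected cover $B'\to B$ of degree $k$. By Mostow rigidity, every finite-index subgroup isomorphic to $\pi_1(B')$ is, up to conjugacy, the image of $\pi_1(B')$ under a local isometry $B'\to B$. Let $\varepsilon$ be a quarter of the injectivity radius of $B$. Partition $B$ into $C_1$ sets of diameter less than $\varepsilon$. Choose an $\varepsilon$-net in $B'$ with at most $C_2k$ points, where $C_2$ depends only on $B$. Two local isometries that send each net point into the same set are $3\varepsilon$-close, hence homotopic. So each isomorphism type accounts for at most $C_1^{C_2k}$ conjugacy classes.

The covers of degree $k$ therefore have at least $(k-1)!\,C_1^{-C_2k}=k^{(1-o(1))k}$ different fundamental groups. They have ample canonical class and $K^2=kK_B^2$.

For $n>2$, multiply them by $n-2$ copies of a curve of genus $2$. The volume remains a constant multiple of $k$. The fundamental groups remain distinct, because a finite product of centreless, directly indecomposable groups determines its factors. ∎

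## 4. Proof of Theorem C

The notation of this section is independent of the previous ones.

### 4.1. The surfaces

Let $\zeta=\exp(2\pi\sqrt{-1}/100)$. Let $\beta:\mathbb P^1_s\to\mathbb P^1_t$ be a map of degree $r=4k+1$ such that:

* its branch values are among $\zeta^0,\dots,\zeta^5$;
* all its ramification indices are $1$ or $5$;
* every fibre contains an unramified point.

It has $2k$ ramification points. We construct many such maps in §4.5.

On $Q=\mathbb P^1_s\times\mathbb P^1_x$, with $t=\beta(s)$, consider the functions
$$\Phi_1=\frac{x^{100}-1}{t^{100}-1},\qquad \Phi_2=\frac{x-t}{x-\zeta t}\prod_{j=0}^{99}\frac{(x-\zeta^j)^{2j}}{(t-\zeta^j)^{2j+1}}.$$
Adjoining their fifth roots gives a Galois extension of $\mathbb C(Q)$ with group $G=\mathbb F_5^2$. The monodromy around a curve $A$ is its *label* $(\operatorname{ord}_A\Phi_1,\operatorname{ord}_A\Phi_2)\in G$. The branch divisor $D$ has the following components, where $i,j\in\mathbb Z/100$.

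| Component | Label |
|---|---|
| horizontal line $H_j=\{x=\zeta^j\}$ | $(1,2j)$ |
| vertical line $V_c=\{s=c\}$, with $c$ an unramified point over $\zeta^i$ | $-(1,2i+1)$ |
| diagonal $\Delta_0=\{x=\beta(s)\}$ | $(0,1)$ |
| diagonal $\Delta_1=\{x=\zeta\beta(s)\}$ | $(0,-1)$ |

There are $b=100r-10k\geq 94r$ vertical lines, and $\Delta_0^2=\Delta_1^2=2r$. The singular points of $D$ are of four types.

* **T (triple points).** These are $V_c\cap H_i\cap\Delta_0$ and $V_c\cap H_{i+1}\cap\Delta_1$, where $\beta(c)=\zeta^i$. The three labels are pairwise independent and have sum zero. There are $n_T=2b$ such points.
* **O (nodes with opposite labels).** These are the points $V_c\cap H_j$ with $j\equiv i+3\pmod5$, and the $2r$ points of $\Delta_0\cap\Delta_1$. There are $n_O=20b+2r$.
* **N (nodes with independent labels).** These are the remaining $n_N=78b$ points $V_c\cap H_j$.
* **C (contact points).** Over each ramification point of $\beta$, each diagonal has contact of order $5$ with one of $H_0,\dots,H_6$. The two labels are independent. There are $n_C=4k$ such points.

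Let $\pi:X\to Q$ be the blow-up of the points of types O and T. Its exceptional curves have label zero. So the normalization of $X$ in our field extension is smooth except over the points of type C.

At a point of type C, translate $x$ and choose a local coordinate $s$ so that the two branches are $x=0$ and $x=s^5$. The cover is then given by
$$u^5=x,\qquad v^5=x-s^5.\tag{4}$$
This is the cone $u^5-v^5=s^5$. Blowing up the vertices of these cones gives a smooth surface $S=S_\beta$, with maps $\varphi:S\to Q$ and $f:S\to\mathbb P^1_s$. The general fibre of $f$ is connected of genus $996$.

The exceptional locus $Z=Z_O+Z_T+Z_C$ of $\varphi$ is a disjoint union of smooth curves:

* over a point of type O, five rational curves of self-intersection $-5$;
* over a point of type T, one curve of genus $6$ and self-intersection $-25$;
* over a point of type C, one curve of genus $6$ and self-intersection $-5$.

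For a component $A$ of $D$, let $R_A\subset S$ be its reduced strict preimage, and put $R=\sum R_A$. The curve $R_A$ is smooth and transverse to $Z$. The map $R_A\to A$ is a $\mathbb Z/5$-cover branched exactly at the points of type N.

If $A$ is a line, $R_A$ is therefore connected of genus at least $2$. Also $R_A^2\le0$, since it lies in a fibre of a map to a curve.

If $A$ is a diagonal, $R_A$ consists of five disjoint sections of $f$. For such a section $R_0$, the projection formula gives $2r=\varphi^*A\cdot R_0=5R_0^2+2r+100r$. Thus $R_0^2=-20r$.

### 4.2. The canonical class

**Proposition 4.1.** *$K_S$ is ample, and $K_S^2$ and $\chi(\mathcal O_S)$ are as in Theorem C.*

*Proof.* We have
$$K_S=\varphi^*K_Q+4R+Z_O+Z_T+5Z_C=\varphi^*\big(K_Q+\tfrac45D\big)-\tfrac35Z_O-\tfrac75Z_T-3Z_C .$$
Let $\Sigma$ be a sum of $11$ horizontal and $11$ vertical components of $D$ that avoid the points of type C. Then $K_Q+\frac15\Sigma$ is ample, and $K_S-\varphi^*(K_Q+\frac15\Sigma)$ is effective and supported on $R\cup Z$. So $K_S$ is big, and positive on all curves not contained in $R\cup Z$. By adjunction it is positive on the components of $R\cup Z$ as well. Hence it is ample, by Nakai's criterion.

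The class $K_Q+\frac45D$ has degrees $398/5$ and $398r/5$ on the two rulings. Therefore
$$K_S^2=2\cdot398^2\,r-9n_O-49n_T-45n_C=1158560k+288990 .$$
Adding Euler characteristics over $Q\setminus D$, $D\setminus\operatorname{Sing}D$ and $\operatorname{Sing}D$ gives
$$e(S)=100-40(b+102)+16n_N+25n_O+25n_T+5n_C=685840k+171870 .$$
Now apply Noether's formula. ∎

### 4.3. The fundamental group

**Proposition 4.2.** *$S$ is simply connected.*

*Proof.* Let $\Omega\subset\mathbb C^*$ be an open sector that contains $\zeta^6,\dots,\zeta^{99}$ and none of $\zeta^0,\dots,\zeta^5$. Identify it with a component of $\beta^{-1}(\Omega)$, and put $W=f^{-1}(\Omega)$. Since $f$ has a section and its base is a sphere, $\pi_1(S)$ is generated by loops in a smooth fibre. So it suffices to prove $\pi_1(W)=1$.

Let $\Gamma$ be the group of all lifts of elements of $G$ to the universal cover of $W$. It is an extension of $G$ by $\pi_1(W)$, so we must show $|\Gamma|\le25$. The group $\Gamma$ is a quotient of $\pi_1(U)$, where $U=(\Omega\times\mathbb P^1)\setminus D$. The fifth powers of the meridians of $D$ are trivial in $\Gamma$, and so are the meridians of the exceptional curves of $\pi$.

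As base point we use the contractible set
$$\mathcal C=\{t\in\Omega:|t|<1\}\times\{1<|x|\le\infty\}\subset U .$$
For $6\le i\le99$, let $v_i$ be the loop that starts at a point $((1-\varepsilon)\zeta^i,x)$ with $|x|>1+\varepsilon$ and turns $t$ once around $\zeta^i$. For any $j$, let $h_j$ be the loop that starts at $(t,(1+\varepsilon)\zeta^j)$ with $|t|<1-\varepsilon$ and turns $x$ once around $\zeta^j$. For small $\varepsilon$, these classes do not depend on the choices.

A small bidisc around $P_{ij}=(\zeta^i,\zeta^j)$ meets $\mathcal C$ in a contractible set. So the local fundamental group of $U$ at $P_{ij}$ has a well-defined image in $\Gamma$. This image is generated by $v_i$ and $h_j$. At a node this is clear, and there the two elements commute. At a triple point, the function $\log(x/\zeta^j)/\log(t/\zeta^i)$ identifies the local group modulo the exceptional meridian with $\pi_1(\mathbb P^1\setminus\{0,1,\infty\})$. It sends $h_j$ and $v_i$ to loops around $0$ and $\infty$ with tails on the negative real axis, and these generate.

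The projection $U\to\Omega\setminus\{\zeta^i\}$ is a fibre bundle with the section $x=\infty$. So $\pi_1(U)$ is generated by the $v_i$ and by loops in the fibre over $t=(1-\varepsilon)\zeta^6$. All punctures of this fibre lie in small discs around the points $\zeta^j$. Hence its fundamental group is generated by elements of the local groups at the points $P_{6,j}$. It follows that the $v_i$ and $h_j$ generate $\Gamma$.

The points of type O give the relations $h_j=v_i^{-1}$ for $j\equiv i+3\pmod5$. Thus the $h_j$ generate $\Gamma$ and depend only on $j$ modulo $5$. Given $j$ and $j'$, choose $i\equiv j'-3\pmod 5$ such that $P_{ij}$ is a node. Then $h_j$ commutes with $v_i=h_{j'}^{-1}$. So $\Gamma$ is abelian of exponent $5$.

Write $\Gamma$ additively, and let $d_0,d_1$ be the meridians of the diagonals. The triple points give
$$v_i+h_i+d_0=0=v_i+h_{i+1}+d_1 .$$
So $h_{i+1}-h_i=d_0-d_1$ is independent of $i$. Therefore $\Gamma$ has two generators, and $|\Gamma|\le25$. ∎

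### 4.4. Rigidity

Let $\mathcal N=\varphi^*T_Q/T_S$ be the normal sheaf of $\varphi$. There is an exact sequence
$$H^0(\varphi^*T_Q)\to H^0(\mathcal N)\to H^1(T_S)\to H^1(\varphi^*T_Q).\tag{5}$$
We show that the last group vanishes and that the first map is onto.

We decompose into eigenspaces for $G$, indexed by linear forms $\chi:G\to\mathbb F_5$. Let $a_A\in\{0,\dots,4\}$ represent the value of $\chi$ on the label of $A$, and put $B=B_\chi=\frac15\sum a_AA$. There are a line bundle $L=L_\chi$ numerically equivalent to $B$ and a section $w$ of $\varphi^*L$ with divisor $\varphi^*B$. After trivializing $L$ generically, $w$ spans the $\chi$-eigenspace of $\mathbb C(S)$ over $\mathbb C(Q)$.

For $\chi\ne0$ there are two cases.

* **(a)** $\chi(0,1)\ne0$. As $j$ runs through five consecutive values, $a_{H_j}$ takes each value $0,\dots,4$ once. The same holds for the vertical lines as $i$ varies.
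* **(b)** $\chi(0,1)=0$. For some $1\le a\le4$, we have $a_A=a$ for all horizontal lines, $a_A=5-a$ for all vertical lines, and $a_A=0$ for the diagonals.

**Lemma 4.3.** $H^1(S,\varphi^*T_Q)=0$.

*Proof.* A meromorphic two-form is holomorphic exactly when it is locally square integrable. Applied to the forms $\varphi^*\eta/w$, this gives the standard decomposition
$$\varphi_*\omega_S=\bigoplus_\chi\omega_Q\otimes L_\chi\otimes\mathcal J(B_\chi),$$
where $\mathcal J$ denotes the multiplier ideal. By Serre duality and Grauert–Riemenschneider vanishing, it suffices to prove
$$H^1\big(Q,\omega_Q\otimes L\otimes M^{-1}\otimes\mathcal J(B)\big)=0\qquad\text{for }M=\mathcal O(2,0),\ \mathcal O(0,2).$$
This is clear for $\chi=0$.

For $\chi\ne0$, choose $11$ horizontal and $11$ vertical components of $D$ that avoid the points of type C. In case (a), choose them with $a_A=1$. Let $\Sigma$ be their sum. The multiplicity of $B$ at a triple point is an integer, and by our choice it equals $1$ at the triple points on $\Sigma$. So $(Q,B)$ is klt along $\Sigma$. Hence the effective divisor $B'=B-\frac15\Sigma$ satisfies $\mathcal J(B')=\mathcal J(B)$. Since $L-M-B'\equiv\frac15\Sigma-M$ is ample, Nadel's vanishing theorem [La, 9.4.8] applies. ∎

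Let $A$ be a component of $D$, with normal bundle $N_A$. Taking normal components defines a map $\varphi^*T_Q\to\varphi^*N_A|_{4R_A}$. It kills $T_S$, because an equation of $A$ vanishes to order $5$ along $R_A$. We obtain a map
$$\rho_A:\mathcal N\to\varphi^*N_A|_{4R_A},$$
which is an isomorphism at the generic points of $R_A$.

**Lemma 4.4.** *If $\sigma\in H^0(\mathcal N)$ and $\rho_A\sigma=0$ for all $A$, then $\sigma=0$.*

*Proof.* The local lifts of $\sigma$ to $\varphi^*T_Q$ are meromorphic vector fields on $S$ with poles only along $Z$. So $\sigma$ is a section of $T_S(mZ)/T_S$ for some $m$. This sheaf is filtered by the line bundles $T_Z(jZ)$ and $\mathcal O_Z((j+1)Z)$ with $1\le j\le m$. They have negative degree on every component of $Z$, since each component has self-intersection at most $-5$. ∎

Now let $\sigma\in H^0(\mathcal N)$ lie in the $\chi$-eigenspace. At the generic point of $A$, the $\chi$-part of $\varphi_*\mathcal O_S$ is generated by $w$, which vanishes to order $a_A$ along $R_A$. So $\rho_A\sigma=0$ if $a_A=4$. If $a_A\le3$, then
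$$\rho_A\sigma=w\,\sigma_A$$
for a unique rational section $\sigma_A$ of $N_A\otimes L^{-1}|_A$.

For a point $P$ of type O, T or C, let $m_P$ be the order of $w$ along the exceptional curves over $P$. Then $m_P\le1$ for type O, $m_P=\frac15\sum_{A\ni P}a_A\le2$ for type T, and $m_P\le8$ for type C.

**Lemma 4.5.** *The sections $\sigma_A$, for $a_A\le3$, have the following properties.*

1. *The poles of $\sigma_A$ lie at points $P$ of types O, T and C, and have order at most $m_P$.*
2. *Let $P$ be of type T, with exceptional curve $E\subset X$. There is a section $\sigma_P$ of $\mathcal O_E(1-m_P)$ that vanishes at the direction of $A$ if and only if $\operatorname{ord}_P\sigma_A\ge1-m_P$. If $\chi=0$, the three values $\sigma_A(P)$ are the normal components of a single vector in $T_PQ$.*
3. *Let $\chi=0$ and let $P\in H\cap\Delta$ be of type C. If both normal bundles are trivialized by $\partial_x$, then $\sigma_H\equiv\sigma_\Delta \pmod{s^4}$ in the coordinates of (4).*

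*Proof.* (1) Write locally $w=u^{a_A}w'$, where $u$ is an equation of $R_A$. Then $w'\sigma_A$ is regular on $R_A$. Over smooth points of $D$, the function $w'$ is a unit. Over a point of type N, it vanishes on $R_A$ to order at most $4$, while $R_A\to A$ has ramification index $5$. So $\sigma_A$ has no pole at these points. Over the remaining points, $R_A\to A$ is étale and $w'|_{R_A}$ has order $m_P$.

(2) Near $E$ we have
$$\pi^*T_Q/T_X=(T_PQ\otimes\mathcal O_E)/\mathcal O_E(-1)\cong\mathcal O_E(1).$$
The fibre of this line bundle at the direction of $A$ is $N_{A,P}$, and its space of global sections is $T_PQ$. Near $E$ the cover $S\to X$ is finite and flat, and the $\chi$-part of the direct image of $\mathcal O_S$ is $\pi^*L^{-1}(m_PE)$. So the image of $\sigma$ in the pullback of $\pi^*T_Q/T_X$ is a section $\sigma_P$ of $\mathcal O_E(1-m_P)$.

To compare it with $\sigma_A$, choose coordinates in which $A$ is the first axis and $\varphi(y,u)=(y,yu^5)$. The map $(\theta_1,\theta_2)\mapsto\theta_2-u^5\theta_1$ identifies $\mathcal N$ with $\mathcal O/(yu^4)$. The two maps that we are comparing become reduction modulo $y$ and reduction modulo $u^4$. Write $\sigma=u^{a_A}p(y,u^5)$. Up to a unit we have $w=y^{m_P}u^{a_A}$. So, up to units, $\sigma_A=y^{-m_P}p(y,0)$ and $\sigma_P=p(0,\cdot)$. This proves the first assertion. For $\chi=0$ we have $w=1$ and no units intervene, which proves the second.

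(3) Let $Z_P$ be the curve over $P$. View a local lift $\theta$ of $\sigma$ as a derivation from $\mathcal O_Q$ to $\mathcal O_S$. Since $x$ vanishes to order $5$ along $Z_P$, the functions $\theta(x)$ glue to a $G$-invariant function on the scheme $4Z_P$. On this scheme,
$$\theta(x-s^5)=\theta(x)-5s^4\theta(s)=\theta(x).$$
Now $H^0(\mathcal O_{4Z_P})=\bigoplus_{j=0}^3H^0(Z_P,\mathcal O(j))$ consists of the polynomials of degree at most $3$ in $s,u,v$. The invariant ones are polynomials in $s$. Restricting to $R_H$ and $R_\Delta$, we see that $\sigma_H$ and $\sigma_\Delta$ agree modulo $s^4$ with the same polynomial. ∎

**Lemma 4.6.** *If $\chi\ne0$, then $\sigma=0$.*

*Proof.* By Lemma 4.4 it suffices to show $\sigma_A=0$ whenever $a_A\le3$.

Let $A$ be horizontal, so that $N_A$ is trivial. In both cases (a) and (b), the numbers $a_V$ for the $90r$ vertical lines over $\zeta^{10},\dots,\zeta^{99}$ have average at least $2$. Hence $L\cdot A\ge36r$. The line $A$ contains at most $20r$ points of type O. Its points of types T and C allow poles of total order at most $2A\cdot(\Delta_0+\Delta_1)=4r$. Since $24r<36r$, we get $\sigma_A=0$.

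Let $A$ be vertical. In the same way $L\cdot A\ge40$, while the poles have total order at most $20+4$. So $\sigma_A=0$.

Next we show that $\sigma_P=0$ at every triple point $P$. Let $\ell\in\{0,1,2\}$ be the number of lines through $P$, not counting the diagonal, with $a_A=4$. The integer $m_P$ is at least $4\ell/5$, so $m_P\ge\ell$. By Lemma 4.5(2) and the previous two paragraphs, $\sigma_P$ has at least $2-\ell$ zeros. It is a section of a line bundle of degree at most $1-\ell$, so it vanishes.

Finally let $A$ be a diagonal, and let $\mathcal T$ be the set of its $b$ triple points. We now know that $\operatorname{ord}_P\sigma_A\geq1-m_P$ for $P\in\mathcal T$. The other poles have total order at most $2r+8\cdot2k\le6r$. Since $a_A\le3$, we also have
$$L\cdot A=B\cdot A\ge\sum_{P\in\mathcal T}\big(m_P-\tfrac35\big).$$
So $\sigma_A$ is a regular section of a line bundle of degree at most
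$$2r-\sum_{\mathcal T}\big(m_P-\tfrac35\big)+\sum_{\mathcal T}(m_P-1)+6r=8r-\tfrac25b<0 .$$
Hence $\sigma_A=0$. ∎

**Lemma 4.7.** *If $\chi=0$, then $\sigma$ comes from a vector field on $Q$.*

*Proof.* Now all $m_P$ vanish, so each $\sigma_A$ is a regular section of $N_A$. Write
$$\sigma_{H_j}=\xi_j\,x\partial_x,\qquad\sigma_{V_c}=\eta_c,\qquad\sigma_{\Delta_\epsilon}=\alpha_\epsilon(s)\,x\partial_x\quad(\epsilon=0,1).$$
Here $\xi_j\in\mathbb C$ and $\eta_c\in T_c\mathbb P^1$. The rational functions $\alpha_\epsilon$ have at most simple poles at the $2r$ points of $\beta^{-1}\{0,\infty\}$, and no other poles. If $c$ is unramified and $\beta(c)=\zeta^i$, Lemma 4.5(2) gives
$$\alpha_0(c)=\xi_i-d\log\beta(\eta_c),\qquad\alpha_1(c)=\xi_{i+1}-d\log\beta(\eta_c).\tag{6}$$

Choose $p(t)=p_{-1}t^{-1}+p_0+p_1t$ with $p(\zeta^i)=\xi_{i+1}-\xi_i$ for $i=6,7,8$. By (6), the function $\alpha_1-\alpha_0-p\circ\beta$ has at least $3r$ zeros. It has at most $2r$ poles, so it vanishes. Every fibre of $\beta$ contains an unramified point, so $p(\zeta^i)=\xi_{i+1}-\xi_i$ for all $i$. Summing over $i$ gives $p_0=0$.

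Hence $p(t)=q(\zeta t)-q(t)$ for some $q$ in the span of $t^{-1},1,t$ with $q(1)=\xi_0$. Then $q(\zeta^j)=\xi_j$ for all $j$. After subtracting the global vector field $q(x)\,x\partial_x$ from $\sigma$, we have $\xi_j=0$ for all $j$, and $\alpha_0=\alpha_1$.

By Lemma 4.5(3), the section $\sigma_{\Delta_0}$ of $N_{\Delta_0}\cong\beta^*T_{\mathbb P^1}$ now vanishes to order at least $4$ at each ramification point. So it equals $d\beta(\eta)$ for a global vector field $\eta$ on $\mathbb P^1_s$. Viewed on $Q$, the field $\eta$ has normal component $-d\log\beta(\eta)\,x\partial_x$ along both diagonals, and is tangent to the horizontal lines. After adding it to $\sigma$, we have $\alpha_0=\alpha_1=0$ and all $\xi_j=0$. By (6), all $\eta_c$ vanish. Now apply Lemma 4.4. ∎

Lemmas 4.3, 4.6 and 4.7 and the sequence (5) give
$$H^1(S,T_S)=0 .$$

### 4.5. Counting the surfaces

Let $k\ge2$. Choose colours $c_1,\dots,c_k\in\{1,2,3\}$ with $c_l\ne c_{l+1}$. On the set $\{0,\dots,4k\}$ consider the $5$-cycles
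$$\gamma_l=(4l-4,\ 4l-3,\ \dots,\ 4l),\qquad 1\le l\le k.$$
Let $\tau_c$ be the product of the cycles of colour $c$, which are disjoint. Each $\tau_c$ has a fixed point, and together they act transitively.

By Riemann's existence theorem, the tuple $(\tau_1,\tau_1^{-1},\tau_2,\tau_2^{-1},\tau_3,\tau_3^{-1})$ defines a connected cover of $\mathbb P^1_t$ of degree $r=4k+1$, with branch values among $\zeta^0,\dots,\zeta^5$. Its total ramification is $8k=2r-2$, so it has genus $0$. It is therefore a map $\beta$ as in §4.1.

The cover determines its coloured $5$-cycles and which of them meet. So it determines the colour sequence up to reversal. We obtain at least $3\cdot2^{k-2}$ non-isomorphic covers.

We claim that, for large $k$, only boundedly many of these covers give the same surface. Suppose that $S$ has two different fibrations with fibres $F,F'$ of genus $996$. Then $F\cdot F'\geq1$, and the Hodge index theorem gives
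$$2K_S^2\le K_S^2\,(F+F')^2\le\big(K_S\cdot(F+F')\big)^2=3980^2 .$$
This fails for large $k$. So an isomorphism $S_\beta\cong S_{\beta'}$ respects the fibrations. After reparametrizing $\beta'$, we get
$$\mu\circ\beta=\mu\circ\beta',$$
where $\mu:\mathbb P^1_t\to\overline M_{996}$ is the moduli map of the fibration obtained from the identity map of $\mathbb P^1_t$.

The fibre of that fibration over $t=0$ is a singular stable curve. It consists of a smooth curve of high genus and five rational curves, each meeting it transversally in five points. So $\mu$ is non-constant. Compose $\mu$ with a non-constant rational function on its image, and let $e$ be the degree of the composite. For a given $\beta$, the function $\beta'$ is then a root of a fixed polynomial of degree $e$ over $\mathbb C(s)$. Since $e$ is independent of $k$, the claim follows.

We have thus constructed at least $c\,2^k$ non-isomorphic surfaces for all $k\geq2$, for some $c>0$. They have ample canonical class and $H^1(T_S)=0$, so they are isolated points of the moduli space. They are simply connected and have the same Chern numbers. Their intersection forms are odd and indefinite, since each surface contains a curve of self-intersection $-5$. So these forms are isomorphic, and the surfaces are orientedly homeomorphic by Freedman's theorem [Fr]. This proves Theorem C. ∎
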